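\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\lead}{top}
\newcommand{\uB}{\underline{B}}
\newcommand{\uC}{\underline{C}}
\newcommand{\uG}{\underline{G}}
\newcommand{\uL}{\underline{L}}
\newcommand{\uM}{\underline{M}}
\newcommand{\uP}{\underline{P}}
\newcommand{\uR}{\underline{R}}
\newcommand{\uT}{\underline{T}}
\newcommand{\uU}{\underline{U}}
\newcommand{\uX}{\underline{X}}

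\begin{document}
\title{Generating pairs in the fibers of the commutator map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large non-abelian finite simple group, we determine the elements which are commutators of generating pairs. Up to automorphism, the only ones which are not are the identity, the $3$-cycles in alternating groups of even degree, and the transvections in those groups $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$ which have trivial center.
\end{abstract}

\maketitle

\section{Introduction}

For a group $G$, let $\xi_G\colon G\times G\to G$ be the commutator map,
$$\xi_G(x,y)=[x,y]=xyx^{-1}y^{-1}.$$
Larsen and Lu \cite{LL} showed that all non-central fibers of $\xi_{\SL_n}$ have the same dimension. For a non-abelian finite simple group $S$, Liebeck, O'Brien, Shalev, and Tiep \cite{LOST} proved Ore's conjecture that every fiber of $\xi_S$ is non-empty. It is natural to ask which fibers contain a pair that \emph{generates} $S$. Equivalently, one asks which conjugacy classes occur as the local monodromy of a connected $S$-Galois cover of an elliptic curve branched at one point, or which values are taken by Higman's invariant of Nielsen classes of generating pairs.

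McCullough and Wanderley \cite{MW} answered this question for $\PSL_2(q)$. Garion and Shalev \cite{GS} showed that the proportion of fibers containing a generating pair tends to $1$ as $|S|\to\infty$. Their averaging method does not reach individual elements. The proof of Ore's conjecture does not settle the question either, since for many elements it finds a solution inside a proper subgroup. In fact, although every non-trivial element of $S$ belongs to a generating pair \cite{GK}, some are not the commutator of one.

In this paper, we give the complete answer for all but finitely many $S$ (Theorem~\ref{main}). The fiber over $g\neq 1$ contains a generating pair, except in two cases. The first is that $S=A_n$ with $n$ even and $g$ is a $3$-cycle. The second is that $S$ is one of $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, so that this group has trivial center, and $g$ is a transvection up to automorphism. We do not determine the finitely many groups which behave differently.

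The main difficulty lies in classical groups of large rank over small fields, at elements which differ from a scalar by a matrix of bounded rank. Lang--Weil estimates are not available there, and the general character bounds are too weak. In \S2, we treat such elements of $\SL_m$ by means of polynomial matrices, in the style of pole assignment in control theory \cite{Rosenbrock}. This reduces the problem to finding a prime polynomial in an arithmetic progression. For the other elements of $\SL_m$, we use the Frobenius formula and a bound of Larsen and Tiep \cite{LT}. Related results on products of two conjugacy classes in linear groups can be found in \cite{LT} and \cite{Sheinfeld}.

In \S3, we reduce the remaining classical groups to $\SL_m$. The idea of prescribing the middle factor of a Gauss decomposition comes from Sourour \cite{Sourour} and Ellers--Gordeev \cite{EG}; we need to control the outer factors as well. In \S4, we show that the resulting pairs generate. Groups of bounded rank are treated in \S5, by a bound on fiber dimensions in the spirit of \cite{LL}. The last two sections deal with alternating groups and with the exceptional fibers. We use the classification of finite simple groups.

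The \emph{support} $\supp g$ of a matrix $g$ is the minimum of $\rk(g-\lambda)$ over all $\lambda$ in an algebraic closure. A matrix of determinant $1$ is \emph{admissible} if it is not scalar and $\rk(g-1)\ge 2$, that is, if it is neither a scalar nor a transvection. In \S\S2--4, $K$ is a field with $Q=p^f$ elements, and a dimension is \emph{large} if it exceeds an absolute constant. In particular, this constant does not depend on $Q$.

\section{Irreducible elements of $\GL_m(K)$}

We call $a\in\GL_m(K)$ \emph{good} if its characteristic polynomial is irreducible and its order is at least $Q^{3m/4}$.

\begin{lem}\label{orders}
Let $m\ge 20$, let $\alpha$ be an eigenvalue of a good element, and let $j\ge 0$. Then $\alpha^{p^j+1}$ has order at least $Q^{m/5}$. The same holds for $\alpha^{p^j-1}$ unless $fm$ divides $j$.
\end{lem}

\begin{proof}
In both cases, the greatest common divisor of the exponent with $p^{fm}-1$ is at most $Q^{m/2}+1$.
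\end{proof}

\begin{lem}\label{Dirichlet}
If $m$ is sufficiently large in terms of $e$, then every invertible residue class modulo a polynomial of degree at most $e$ in $K[z]$ contains the characteristic polynomial of a good element of $\GL_m(K)$.
\end{lem}

\begin{proof}
By Weil's theorem for Dirichlet $L$-functions \cite[Chapter~4]{Rosen}, at least $Q^{m-e}-O(eQ^{m/2})$ elements of $\F_{Q^m}^\times$ have characteristic polynomial in the given class. The number of elements of order less than $Q^{3m/4}$ is at most $Q^{3m/4}$ times the number of divisors of $Q^m-1$, so it is $O(Q^{4m/5})$. All other elements have degree $m$ over $K$.
\end{proof}

\begin{prop}\label{linear}
Let $m$ be large, $\ell\in\SL_m(K)$ admissible, and $\delta\in K^\times$. There is a good element $a$ of determinant $\delta$ such that $\ell a$ is $\SL_m(K)$-conjugate to $a$, and only scalar matrices commute with both $a$ and $\ell$.
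\end{prop}

\begin{proof}
We are free to replace $\ell$ by a $\GL_m(K)$-conjugate. The centralizer of a good element $a$ is the field $K[a]$, whose norm map is surjective. It therefore suffices to make $\ell a$ and $a$ conjugate in $\GL_m(K)$. Let $s=\supp\ell$. We distinguish two cases, in terms of an absolute constant $s_0$ to be chosen in the first.

\smallskip
\emph{Case 1: $s\ge s_0$.} By \cite[\S5]{LT}, there is an absolute constant $c>0$ such that
\begin{equation}\label{LTbound}
\frac{|\chi(\ell)|}{\chi(1)}\le \chi(1)^{-cs/m}
\end{equation}
for all irreducible characters $\chi$ of $\SL_m(K)$. After halving $c$, this also holds for $\GL_m(K)$. Indeed, a non-linear irreducible character of that group has degree at least $m^2$, and its restriction has at most $m$ constituents, all of the same degree.

By Lemma~\ref{Dirichlet}, we can fix a good $a$ of determinant $\delta$. For a uniformly random conjugate $\ell'$ of $\ell$, the probability that $\ell'a$ is conjugate to $a$ is
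\begin{equation}\label{Frob}
\frac1{Q^m-1}\sum_\chi |\chi(a)|^2\frac{\chi(\ell)}{\chi(1)}.
\end{equation}
The group $\GL_m(K)$ has at most $Q^m$ irreducible characters. Those which do not vanish at $a$ are primary, attached to a divisor $d$ of $m$ and a hook partition of $m/d$, and they satisfy $|\chi(a)|\le d$ (\cite{Green}; see \cite[\S4]{LRS}). For $d\ge2$, their degree is at least $\prod_{i\le m,\ d\nmid i}(Q^i-1)\ge Q^{m^2/5}$. For $d=1$ and $0\le j<m$, the hook with leg $j$ gives $Q-1$ characters of degree at least $Q^{jm/2}$, and those with $j=0$ are linear. By (\ref{LTbound}), the sum in (\ref{Frob}) differs from $Q-1$ by at most
$$(Q-1)\sum_{j\ge1}Q^{-csj/2}+m^2Q^{m-csm/5}.$$
If $s_0$ is large enough, the probability (\ref{Frob}) is thus at least $Q^{-m}/2$.

If a non-scalar matrix commutes with $a$ and $\ell'$, then $\ell'$ lies in the centralizer $\GL_{m/d}(Q^d)$ of one of the fewer than $m$ subfields of $K[a]$ of degree $d>1$ over $K$. For given $d$, this has probability $\pi(\ell)/\pi(1)$, where $\pi$ is a permutation character of degree at least $Q^{m^2/2}/4$. The constituents of $\pi$ of degree at most $Q^{m^2/10}$ contribute at most $Q^{m+m^2/5}$ to $\pi(\ell)$. Applying (\ref{LTbound}) to the others, we get
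$$\frac{\pi(\ell)}{\pi(1)}\le 4Q^{m-3m^2/10}+Q^{-csm/10}\le Q^{-2m}$$
for $s_0$ large enough. Hence some $\ell'$ has both required properties.

\smallskip
\emph{Case 2: $s<s_0$.} As $m$ is large, $\ell=\lambda\ell_0$ with $\lambda\in K^\times$ and $\rk(\ell_0-1)=s$. Let $M\in\GL_s(K)$ represent the action of $\ell_0$ on the image of $\ell_0-1$. The class of $M$ determines the Jordan form of $\ell_0$, and $\det M=\lambda^{-m}$. Every invertible matrix is conjugate to the product of an upper and a lower triangular matrix \cite{Sourour}. We may therefore assume
$$M=A^{-1}A',\qquad \det A=(-1)^m\delta,$$
with $A$ upper and $A'$ lower triangular.

Fix $\nu$ sufficiently large in terms of $s_0$. Set $\nu_1=\cdots=\nu_{s-1}=\nu$ and $\nu_s=m-(s-1)\nu>\nu$. We identify $K^m$ with the space of columns $v\in K[z]^s$ with $\deg v_i<\nu_i$, and we write $\lead(v)\in K^s$ for the column of coefficients of $z^{\nu_i-1}$ in $v_i$. Let $D$ be an $s\times s$ polynomial matrix in which $D_{ii}$ is monic of degree $\nu_i$ and the other entries of row $i$ have smaller degree. Then
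$$av=zv-D\lead(v)$$
is multiplication by $z$ on $K[z]^s/DK[z]^s$, so it has characteristic polynomial $\det D$. Let $a'$ be defined in the same way by $D'$, and suppose that $D(0)=A$ and $D'(0)=A'$. Since $(av)(0)=-A\lead(v)$, we have
$$a'a^{-1}v=v+(D'-D)A^{-1}v(0).$$
If $D'-D$ is injective on $K^s$, then $a'a^{-1}-1$ has rank $s$, and $a'a^{-1}$ acts on its image by $M$. In that case $\lambda a'a^{-1}$ is conjugate to $\ell$. We will arrange this together with
\begin{equation}\label{dets}
\det D=\psi(z),\qquad \det D'=\lambda^{-m}\psi(\lambda z),
\end{equation}
where $\psi$ is the characteristic polynomial of a good element. Then $\det a=\delta$, and $\lambda a'$ is conjugate to $a$.

If $s=1$, choose such a $\psi$ with $\psi(0)=A$ and define $D,D'$ by (\ref{dets}). Admissibility gives $\lambda\ne1$. By Lemma~\ref{orders}, $\lambda$ is not a ratio of roots of $\psi$, so $D'\neq D$.

If $s\ge2$, write
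$$D=\begin{pmatrix}\Delta&b\\ \gamma&\varphi\end{pmatrix},\qquad
\det D=\varphi\mu+\eta,\qquad \mu=\det\Delta,\qquad \eta=-\gamma\adj(\Delta)b,$$
where $\Delta$ has size $s-1$, and similarly for $D'$. All entries are to have the constant terms prescribed by $A$ and $A'$. We take $\Delta,\Delta'$ triangular, constant off the diagonal, with irreducible diagonal entries of degree $\nu$. By Weil's theorem again, there are enough choices to make $\mu(z)\mu'(z/\lambda)$ squarefree.

Choose the entries of $b,\gamma,b',\gamma'$ at random, of degree less than $\nu$. Modulo a prime factor of $\mu$, the matrix $\adj(\Delta)$ has rank one, so this prime divides $\eta$ with probability at most $2Q^{1-\nu}$. The same holds for $\mu'$ and $\eta'$. The probability that $b'-b\in(\Delta'-\Delta)K^{s-1}$ is at most $Q^{s-\nu}$, as is the probability that the entries of $\gamma'-\gamma$ are linearly dependent over $K$. We can avoid all these events. Then $D'-D$ is injective on $K^s$ for any $\varphi,\varphi'$, and the conditions
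$$\psi(0)=\det A,\qquad \psi\equiv\eta \pmod\mu,\qquad \lambda^{-m}\psi(\lambda z)\equiv\eta'\pmod{\mu'}$$
define an invertible residue class modulo $z\mu(z)\mu'(z/\lambda)$. This modulus has bounded degree, so Lemma~\ref{Dirichlet} supplies $\psi$. Equations (\ref{dets}) now define monic polynomials $\varphi,\varphi'$ of degree $\nu_s$. They have the right constant terms because $\mu(0)\mu'(0)\neq0$ and $\det A'=\lambda^{-m}\det A$.

Finally, for any $s\ge 1$, the matrices commuting with $a$ and $a'$ form a field. This field stabilizes the subspaces $\bigcap_{j<k}\ker\bigl((a'-a)a^j\bigr)$, which have codimension $\sum_i\min(k,\nu_i)$. For $k=\nu$ and $k=\nu+1$ these codimensions differ by $1$, so the field is $K$.
\end{proof}

\section{Gauss decompositions}

Let $G$ be $\SU_n(q)$, $\Sp_n(q)$, or $\Omega^\epsilon_n(q)$, with natural module $V=K^n$. Thus $Q=q^2$ in the unitary case and $Q=q$ otherwise, and $q$ is odd for orthogonal groups of odd dimension. Let $m$ be the Witt index, so that $n=2m+n_0$ with $n_0\le2$. We call a subspace \emph{singular} if it is totally singular (totally isotropic in the unitary and symplectic cases).

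Two singular $m$-spaces $E,E^*$ are \emph{opposite} if they pair non-degenerately. In that case we put $V_0=(E+E^*)^\perp$, an anisotropic space of dimension $n_0$. We write $L$ for the stabilizer in $G$ of both $E$ and $E^*$, and $U$, $U^-$ for the unipotent radicals of the stabilizers of $E$, $E^*$. We regard $\SL(E)$ as a normal subgroup of $L$ acting trivially on $V_0$.

Every orbit of the isometry group on non-zero vectors has at least $Q^{n-2}$ elements. So if $Y$ is a uniformly random singular $k$-space and $Z$ is a fixed $j$-space, then
\begin{equation}\label{random}
\Pr[Z\cap Y^\perp\ne0]\le Q^{j+2-k},\qquad \Pr[Y\cap Z^\perp\ne0]\le Q^{k+2-j}.
\end{equation}

\begin{lem}\label{witness}
Let $g\in G$ and $m/20\le k\le m$. With probability tending to $1$ as $m\to\infty$, uniformly in $Q$ and $g$, a random singular $k$-space $Y$ has the following properties:
\begin{enumerate}
\item $\dim(g-\lambda)Y\ge\min(2,\rk(g-\lambda))$ for all $\lambda\in K$;
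\item the pairing of $gY$ with $Y$ has rank at least $\min(2,\supp g)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply (\ref{random}) for each $\lambda$ to a subspace of $\ker(g-\lambda)^\perp$ of dimension $\min(2,\rk(g-\lambda))$.

For (2), let $N=\{v\in Y\mid gv\in Y^\perp\}$. If $v$ is singular and not an eigenvector of $g$, then conditionally on $v\in Y$, the probability that $v\in N$ is at most $Q^{3-k}$, by the same orbit estimate in $v^\perp/Kv$. The expected number of non-eigenvectors in $N$ is therefore at most $Q^3$. If $\dim N\ge k-1$ and $N$ is not contained in an eigenspace, there are at least $Q^{k-1}/4$ of them. So with high probability, either $N$ has codimension at least $2$ in $Y$, or it lies in an eigenspace. In the latter case, (2) follows from (1).
\end{proof}

A singular $k$-space $Y$ is \emph{transverse} to a singular $m$-space $E$ if $Y\cap E^\perp=0$. The image $\bar E$ of $E\cap Y^\perp$ in $Y^\perp/Y$ is then a maximal singular subspace. If $Y$ is transverse to both $E$ and $E'$, we write $\rho_Y(E,E')$ for the rank of the pairing of $\bar E$ with $\bar E'$, which is also the codimension of $\bar E\cap\bar E'$ in $\bar E$. We have
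\begin{equation}\label{rho}
\rho_Y\ge\rho_0-2k,\qquad\text{and}\qquad \rho_Y=\rho_0\ \text{ if }\ Y\cap(E\cap E')^\perp=0.
\end{equation}
The second statement holds because its hypothesis gives $E=(E\cap Y^\perp)+(E\cap E')$, and likewise for $E'$.

The next lemma makes no assumption on the size of $m$.

\begin{lem}\label{complete}
Let $g\in G$, let $E$ be a singular $m$-space, and let $Y_0$ be transverse to $E$ and $gE$, with $\rho=\rho_{Y_0}(E,gE)\ge1$. There exists $E^*\supset Y_0$, opposite to $E$, such that $g\in U^-\SL(E)U$ and the following hold.
\begin{enumerate}
\item If $G$ is orthogonal and $n_0>0$, then $gV_0\neq V_0$.
\item If $G$ is unitary, $n_0=1$, and $gV_0=V_0$, then $g$ acts trivially on $V_0$ and $\rho=1$. If moreover $g$ is admissible, then $\supp g\ge2$.
\item If $G$ is symplectic and $p=2$, then $g$ does not preserve the quadratic form which polarizes to the given form and vanishes on $E$ and $E^*$.
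\end{enumerate}
\end{lem}

\begin{proof}
Put $E'=gE$. Starting from $Y=Y_0$, we enlarge $Y$ in steps, working each time in $Y^\perp/Y$. As long as $\bar E\cap\bar E'\ne0$, we add a singular vector which is not orthogonal to this intersection. By (\ref{rho}), we reach a stage where $\bar E$ and $\bar E'$ are opposite, of dimension $\rho$.

If $G\neq\Omega_n^+(q)$, we then repeatedly add a singular vector of the form
\begin{equation}\label{step}
e+e'+b,\qquad e\in\bar E,\quad e'\in\bar E',\quad b\in(\bar E+\bar E')^\perp,\quad (e,e')\ne0,
\end{equation}
with $b\neq0$ if $n_0>0$. Such vectors exist, and the new spaces $\bar E\cap e'^\perp$ and $\bar E'\cap e^\perp$ are again opposite. We stop when they have dimension $1$. If $G=\Omega_n^+(q)$, then $\rho$ is even, since $E$ and $E'$ are in the same family. In this case we add planes $\langle e_1+e_2',e_2-e_1'\rangle$, where $(e_i)$ and $(e_i')$ are dual bases of $\bar E$ and $\bar E'$, and we stop at dimension $2$.

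Provisionally choose any $E^*\supset Y$ opposite to $E$. Write $E=E_1\oplus E_2$ with $E_1=E\cap Y^\perp$, and let
$$V_1=(E_2+Y)^\perp=E_1\oplus V_0\oplus E_1^*,\qquad E_1^*=E^*\cap V_1.$$
Let $U_1\le U$ and $U_1^-\le U^-$ be the subgroups acting trivially on $V_1^\perp$. They generate the rank one group $G_1$ attached to the last simple root. It is $\SL_2(q)$, $\SU_3(q)$, $\PSL_2(q)$, or $\PSL_2(q^2)$. Its torus $H_1=G_1\cap L$ satisfies $L=\SL(E)H_1$. A calculation in $\SL_2$ and $\SU_3$ shows the following. If $h\in G_1$ moves $E_1$ and $\tau\in H_1$, then there is $u\in U_1$ such that
\begin{equation}\label{rankone}
uh\in u^-\tau U_1\quad\text{for some } u^-\in U_1^-\setminus\{1\}.
\end{equation}
Indeed, the upper left entry of $uh$ takes every non-zero value as $u$ varies.

Let $R$ be the unipotent radical of the stabilizer of $Y$. It is normalized by $G_1$, is contained in $U^-\SL(E)$, and acts transitively on the singular complements of $Y^\perp$. Hence $gE=rhE$ for some $r\in R$ and some $h\in G_1$ which moves $E_1$. Write $g=rh\pi$ with $\pi\in LU$. Choose $\tau\in H_1$ with $\tau\pi\in\SL(E)U$, and then $u$ as in (\ref{rankone}). We obtain
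$$ugu^{-1}\in Ru^-\SL(E)U\subset U^-\SL(E)U.$$
Replacing $g$ by $ugu^{-1}$ amounts to replacing $E^*$ by $u^{-1}E^*$, which still contains $Y$. We make this replacement.

In cases (1) and (3), $u^-E_1$ is a singular line $Kv\subset V_1$ distinct from $E_1$ and $E_1^*$, and $gE$ meets $v+Y$. In case (1), $v\notin V_0^\perp$, so $gE\not\subset V_0^\perp$. In case (3), the quadratic form is non-zero on $v+Y$, so it does not vanish on $gE$.

In case (2), let $v_0$ span $V_0$. Since $g\in U^-\SL(E)U$, it maps some vector of $v_0+E$ into $v_0+E^*$. As $g$ stabilizes $V_0$ and $V_0^\perp$, this forces $gv_0=v_0$. Also, $v_0$ is orthogonal to $E$, $E'$, and $Y$. If $\rho\ge2$, a step (\ref{step}) occurred. At that step the image of $v_0$ was a non-zero multiple of the non-singular vector $b$, so it was not orthogonal to $e+e'+b$. This is a contradiction, so $\rho=1$. Finally, if $\rk(g-\lambda)=1$ with $\lambda\ne1$, then $v_0\in(g-\lambda)V=(g-\lambda)E\subset V_0^\perp$, which is impossible.
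\end{proof}

\begin{prop}\label{Gauss}
Let $m$ be large and $g\in G$ admissible. There are opposite singular $m$-spaces $E,E^*$ such that
$$g=u^-\ell u,\qquad u^-\in U^-,\quad \ell\in\SL(E),\quad u\in U,$$
where $\ell$ is admissible as an endomorphism of $E$. Moreover, $g$ does not stabilize $E$, $E^*$, or (if it is non-zero) $V_0$, and the conclusion of Lemma~\ref{complete}(3) holds.
\end{prop}

\begin{proof}
By Lemma~\ref{witness} with $k=m$, there is an $E$ with $\dim(g-1)E\ge2$ and $\rho_0(E,gE)\ge\min(2,\supp g)$. In particular, $(g-\lambda)E\neq0$ for all $\lambda\in K$.

Let $k=\lfloor m/10\rfloor$. By (\ref{random}) and Lemma~\ref{witness}, there is a singular $k$-space $Y_0$ with all of the following properties:
\begin{itemize}
\item $Y_0$ is transverse to $E$ and $gE$;
\item if $\rho_0\le m/2$, then $Y_0\cap(E\cap gE)^\perp=0$;
\item $gY_0\not\subset Y_0^\perp$;
\item the image of $(g-\lambda)E$ in $V/Y_0^\perp$ is non-zero for all $\lambda\in K$, and has dimension at least $2$ for $\lambda=1$.
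\end{itemize}
By (\ref{rho}), $\rho_{Y_0}(E,gE)\ge\min(2,\supp g)$. We apply Lemma~\ref{complete}, whose parts (1) and (2) give the assertion about $V_0$. Clearly $gE\ne E$, and $gE^*\neq E^*$ because $gY_0\not\subset Y_0^\perp$. For $e\in E$, we have $\ell e\equiv ge$ modulo $(E^*)^\perp\subset Y_0^\perp$. The last property of $Y_0$ therefore shows that $\ell$ is admissible.
\end{proof}

\section{Classical groups of large rank}

We use Aschbacher's theorem \cite{Aschbacher} in the form given in \cite[Theorem~1.2.1]{KL}. A proper subgroup of a quasisimple classical group either lies in a member of one of the geometric families $\cC_1,\ldots,\cC_8$, or belongs to the family $\mathcal S$ of groups which are almost simple modulo scalars.

\begin{lem}\label{small}
In a subgroup of type $\cC_6$ or $\mathcal S$ of a classical group on $K^n$, every element has order $Q^{o(n)}$ modulo scalars, uniformly in $Q$ as $n\to\infty$.
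\end{lem}

\begin{proof}
A group of type $\cC_6$ has order $n^{O(\log n)}$ modulo scalars. By \cite{LaSe}, so does a group in $\mathcal S$ whose socle is of Lie type in characteristic different from $p$. Sporadic socles give bounded orders. An alternating socle has degree at most $n+2$, which gives element orders $\exp O(\sqrt{n\log n})$.

Suppose that the socle is of Lie type and absolute rank $r$ over $\F_{p^e}$. Element orders in its automorphism group are $p^{O(re)}$, so we must show $re/f=o(n)$. The definition of $\mathcal S$ excludes the natural module of a classical socle. If $e\le f$, it follows from \cite[Proposition~5.4.11]{KL} that $r=O(\sqrt n)$. If $e>f$, then Steinberg's tensor product theorem shows that $f$ divides $2e$ or $3e$ and that $n\ge\max(2,r)^{e/f}$ \cite[5.4.6, 5.4.7]{KL}. Hence $re/f\le n^{3/4}\log_2n$.
\end{proof}

\begin{thm}\label{classical}
Let $n$ be large, let $q$ be any prime power, and let $G$ be $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, or $\Omega_n^\epsilon(q)$. Every admissible $g\in G$ is the commutator of a pair of generators of $G$.
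\end{thm}

\begin{proof}
If $G=\SL_n(q)$, put $m=n$, and let $x=a$ be given by Proposition~\ref{linear} for $\ell=g$ and $\delta=1$.

Otherwise, write $g=u^-\ell u$ as in Proposition~\ref{Gauss}. Let $t_0$ be the identity of $V_0$ if $n_0\le1$, and a rotation of order $q+1$ if $n_0=2$. Choose $\delta$ so that, for $a\in\GL(E)$ of determinant $\delta$, the isometry $t$ which acts by $a$ on $E$, by $t_0$ on $V_0$, and stabilizes $E^*$ belongs to $G$. Take $a$ from Proposition~\ref{linear} and put
$$x=u^{-1}t,\qquad\text{so that}\qquad gx=u^-\ell t.$$

In all cases, let $\alpha$ be an eigenvalue of $a$. Apart from those of $t_0$, the eigenvalues of $x$ are the $\alpha^{Q^i}$ and, if $G\ne\SL_n(q)$, the $m$ conjugates of $\alpha^{-1}$ or $\alpha^{-q}$. Lemma~\ref{orders} shows that they are distinct, and that
\begin{equation}\label{ratio}
\parbox{0.8\textwidth}{the ratio of two distinct eigenvalues of $x$, not both belonging to $t_0$, has order at least $Q^{m/5}$.}
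\end{equation}
In particular, $t$ centralizes no non-trivial unipotent element, so all elements of $Ut$ and of $U^-t$ are conjugate to $t$ in $G$. As $\ell t$ is $\SL(E)$-conjugate to $t$, we conclude in all cases that $gx=yxy^{-1}$ for some $y\in G$. Thus $g=[y,x]$. We show that $H=\langle x,y\rangle$ is not of any of Aschbacher's types.

\smallskip
\emph{Reducible subgroups $(\cC_1)$.} For $\SL_n(q)$, $x$ itself is irreducible. Otherwise, $V$ is the sum of at most three non-isomorphic irreducible $x$-modules. If $H$ stabilizes a proper non-zero subspace $Z$, then after replacing $Z$ by $Z^\perp$ if necessary, we may assume it is one of these. Then $Z=yZ$ is also the irreducible $gx$-module with the same characteristic polynomial. Now $x$ stabilizes $E$ and $E^\perp$, while $gx$ stabilizes $E^*$ and $(E^*)^\perp$. According to the characteristic polynomial, $Z$ is therefore $E$, $E^*$, or $E^\perp\cap(E^*)^\perp=V_0$. But $g$ stabilizes none of them.

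\smallskip
\emph{Imprimitive and field extension subgroups $(\cC_2,\cC_3)$.} Here $H$ permutes the summands of a decomposition into subspaces of equal dimension. In type $\cC_2$ it is a decomposition of $V$. In type $\cC_3$ it is the eigenspace decomposition of $V\otimes\bar K$ under a field $K'\subset\mathrm{End}(V)$ of prime degree over $K$.

On the span of a non-trivial $x$-cycle of summands, the spectrum of the semisimple element $x$ is invariant under a non-trivial root of unity of order at most $n$. By (\ref{ratio}), this requires that $n_0=2$, that the summands be lines, and that all but two of them be fixed. That is impossible in type $\cC_2$, since $x$ then has no eigenvalue in $K$, and in type $\cC_3$, since $n$ is not prime. Hence $x$ fixes every summand, and so do $yxy^{-1}$ and $g$.

For $\SL_n(q)$, this contradicts Proposition~\ref{linear}. For the other groups, in type $\cC_2$, one summand must be $E$, which $g$ does not stabilize. In type $\cC_3$, the field $K'$ commutes with $x$ and $gx$, so it stabilizes $E$ and $(E^*)^\perp$. It then commutes with $a$ and $\ell a$ on $E\cong V/(E^*)^\perp$, again contradicting Proposition~\ref{linear}.

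\smallskip
\emph{Tensor products $(\cC_4,\cC_7)$.} For some $c\le\lfloor\log_2n\rfloor!$, we would have $x^c=x_1\otimes x_2$, where $x_1\in\GL_k(K)$ and $2\le k\le\sqrt n$. A ratio of eigenvalues of $x_1$ has order at most $Q^{2\sqrt n}$. So $\alpha/\beta$ would have order at most $cQ^{2\sqrt n}$ for some eigenvalue $\beta\ne\alpha$ of $x$, contrary to (\ref{ratio}).

\smallskip
\emph{Subfield and classical subgroups $(\cC_5,\cC_8)$.} If $H$ is defined modulo scalars over a proper subfield $\F_{p^e}$, the spectrum of $x^{Q-1}$ is stable under $\beta\mapsto\beta^{p^e}$. If $G=\SL_n(q)$ and $H$ preserves a non-degenerate form up to scalars, this spectrum is stable under some $\beta\mapsto\beta^{-p^j}$. Both contradict Lemma~\ref{orders}. There remain the orthogonal subgroups of $\Sp_n(q)$ for even $q$. The zeros of an $H$-invariant quadratic form on $E$ form an $x$-stable subspace of codimension at most $1$, so the form vanishes on $E$. Using $gx$, we see that it vanishes on $E^*$. This contradicts Lemma~\ref{complete}(3).

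\smallskip
Types $\cC_6$ and $\mathcal S$ are excluded by (\ref{ratio}) and Lemma~\ref{small}. Hence $H=G$.
\end{proof}

\section{Groups of bounded rank}

Let $\uG$ be a simply connected simple algebraic group of rank $r$ over $\bar\F_p$. Fix opposite Borel subgroups $\uB=\uT\,\uU$ and $\uB^-=\uT\,\uU^-$, and let $W$ be the Weyl group. Let $g\in\uG$ be non-central, with conjugacy class $\uC$ of dimension $d$.

It is well known that $d\ge2r$. We call $g$ \emph{exceptional} if it is unipotent and $d=2r$. The exceptional elements are the transvections in types $A$ and $C$, and the short root elements in type $B_r$, $r\ge2$, when $p=2$; see \cite{LiSe}.

\begin{lem}\label{Levi}
Let $\uL$ be a Levi subgroup of semisimple rank $r'<r$. Let $\ell\in\uL$ lie in the closure of $\uC$ and centralize no simple factor of $\uL$, and let $d'$ be the dimension of its $\uL$-class. Then $d-d'\ge2(r-r')$. The inequality is strict if $\ell\in[\uL,\uL]$ and $g$ is not exceptional.
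\end{lem}

\begin{proof}
If $r'=0$, this is the fact just recalled, since $\ell=1$ forces $g$ to be unipotent. Assume $r'>0$, and let $\uL$ correspond to a set $I$ of simple roots. Let $\uR^\pm$ be the unipotent radicals of the standard and opposite parabolic subgroups, with Lie algebras $\mathfrak r^\pm$. Intersecting the centralizer of $\ell$ with the open cell $\uR^-\uL\,\uR^+$ gives
\begin{equation}\label{cell}
d\ge\dim\ell^{\uG}\ge d'+\rk(\ell-1\mid\mathfrak r^+)+\rk(\ell-1\mid\mathfrak r^-).
\end{equation}

Fix a connected component $I_1$ of $I$. For each simple root $\alpha\notin I$, let $\beta_\alpha$ be the sum of the simple roots outside $I_1$ on the shortest path from $I_1$ to $\alpha$. These $r-r'$ roots have distinct restrictions to $Z(\uL)^\circ$, so they are weights of distinct $\uL$-composition factors $N_\alpha$ of $\mathfrak r^+$. The simple factor belonging to $I_1$ acts non-trivially on each $N_\alpha$, so $\ell$ acts as a non-scalar. The same applies to $\mathfrak r^-$, which proves the inequality.

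Suppose that equality holds and $\ell\in[\uL,\uL]$. By (\ref{cell}), $\ell\in\uC$, and $\ell$ acts on every $N_\alpha$ as a transvection. If $I$ had a second component, then $\ell$ would act on some $N_\alpha$ as a tensor product of two non-scalar matrices, which is never a transvection. So $[\uL,\uL]$ is simple. A connected irreducible simple linear group containing a transvection is a full special linear or symplectic group \cite{McL}. It follows that $\ell$ is exceptional in $[\uL,\uL]$. Hence $g$ is unipotent and $d=2r'+2(r-r')=2r$.
\end{proof}

For regular elements $t,t'\in\uT$, let
$$\uX(t,t')=\{g'\in\uC\mid g't\text{ is conjugate to }t'\}.$$

\begin{prop}\label{dimension}
With this notation:
\begin{enumerate}
\item $\dim\uX(t,t')\le d-r$.
\item If $\uM\supset\uT$ is a proper connected reductive subgroup, then $\uX(t,t')\cap\uM$ has dimension less than $d-r$.
\item Suppose that $g$ is not exceptional and that $w(t)t^{-1}$ has order greater than $r+3$ for all $w\in W\setminus\{1\}$. If $\uP\supset\uT$ is a proper parabolic subgroup, then $\uC\cap\{[v,t]\mid v\in\uP\}$ has dimension less than $d-r$.
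\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $\dim\uG$. Let $\uM$ be as in (2). It meets the closure of $\uC$ in finitely many $\uM$-classes; let $\ell$ belong to one of them. Let $\uM_1$ be the product of the simple factors of $\uM$ which $\ell$ does not centralize, and let $r'$ be its rank. There are finitely many $\uM$-classes of conjugates of $t'$ in $\uM$. So (1), applied to the simply connected covers of these factors, gives
\begin{equation}\label{induct}
\dim\{\ell'\in\ell^{\uM}\mid \ell't\text{ is conjugate in }\uG\text{ to }t'\}\le\dim\ell^{\uM}-r'.
\end{equation}
Let $\uL$ be the centralizer of $Z(\uM_1\uT)^\circ$. It is a Levi subgroup of semisimple rank $r'$ which contains $\ell$, and $\ell$ centralizes none of its simple factors. Moreover $\dim\ell^{\uM}\le d':=\dim\ell^{\uL}$. If $r'<r$, Lemma~\ref{Levi} shows that the right side of (\ref{induct}) is less than $d-r$. If $r'=r$, the same is true, since $\dim\ell^{\uM}=d$ would imply $\uC\subset\uM$. This proves (2).

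Next, let $\uP=\uM\,\uR$ be a proper parabolic subgroup with Levi factor $\uM\supset\uT$. The projection $\ell\in\uM$ of an element of $\uC\cap\uP$ lies in the closure of $\uC$, and now $\dim\ell^{\uM}=d'$. By \cite[Proposition~1.2]{Lusztig}, $\dim(\uC\cap\ell\uR)\le(d-d')/2$. The part of $\uX(t,t')\cap\uP$ lying over $\ell^{\uM}$ therefore has dimension at most
\begin{equation}\label{parabolic}
d'-r'+\frac{d-d'}2=d-r'-\frac{d-d'}2\le d-r.
\end{equation}
In the situation of (3), $\ell$ is a product of commutators $[v_i,t]$, with one $v_i$ in each simple factor of $\uM$. If $[v_i,t]$ is central in its factor, it equals $w(t)t^{-1}$ for some $w\in W$ and has order at most $r+3$, so it is trivial. Hence $\ell\in\uM_1=[\uL,\uL]$, and (\ref{parabolic}) is strict by Lemma~\ref{Levi}. This proves (3).

There are finitely many proper connected subgroups containing $\uT$, and each is reductive or lies in a proper parabolic subgroup. To prove (1), it remains to consider points $g'\in\uX(t,t')$ lying in none of them. We claim that the map sending $k\in\uG$ to the image of $kg'k^{-1}t$ in $\uT/W$ is smooth at $k=1$. The differentials of the fundamental characters at the regular semisimple element $g't$ are independent and, after right translation to $\mathfrak g^*$, are fixed by $g't$. So if the claim fails, some non-zero $\lambda\in\mathfrak g^*$ is fixed by $g't$ and $g'$, hence by $t$. It is then fixed by the maximal tori containing $t$ and $g't$, so its connected stabilizer contains $\uT$ and $g'$. This stabilizer is proper, because the coroots span the Lie algebra of $\uT$. This contradiction proves the claim, and (1) follows.
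\end{proof}

Now let $F$ be a Steinberg endomorphism of $\uG$ which stabilizes $\uB$ and $\uT$. Put $G=\uG^F$ and $T=\uT^F$. Let $q$ be the absolute value of the eigenvalues of $F$ on the character group of $\uT$. For the rest of this section, $q$ is large and all constants may depend on $r$. Thus $|T|$ and $|g^G|$ are of order $q^r$ and $q^d$.

All varieties that occur will have bounded complexity. Such a subvariety of $\uG$ of dimension $e$ contains $O(q^e)$ points of $G$. This holds for the Suzuki and Ree groups as well \cite[Theorem~4.2]{LP}.

\begin{prop}\label{many}
Let $g\in G$ be neither central nor exceptional. There is $c=c(r)>0$ such that $|\uX(t,t)\cap g^G|\ge cq^{d-r}$ for at least $cq^r$ regular elements $t\in T$.
\end{prop}

\begin{proof}
Suppose first that $G={}^2G_2(Q)$, where $Q=q^2$. By \cite{Ward}, the non-trivial characters which do not vanish at a regular $t\in T$ consist of three of degree at least $Q^2-Q+1$ and fewer than $Q$ of degree $Q^3+1$. They satisfy $|\chi(t)|\le2$ and $|\chi(g)|\le|C_G(g)|^{1/2}\le Q^{3/2}$. The analogue of (\ref{Frob}) gives $|\uX(t,t)\cap g^G|=(1+o(1))|g^G|/|T|$. We exclude this case from now on.

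For $g'=u^-hu$ in the big cell $\uU^-\uT\,\uU$, write $h(g')=h$. Suppose that $t$ and $ht$ are regular. There is a unique $v\in\uU$ with $u^{-1}t=v^{-1}tv$, and
$$vg'v^{-1}t=v(u^-ht)v^{-1}.$$
Thus $g'\mapsto vg'v^{-1}$ maps $\uC\cap\uU^-h\uU$ to $\uX(t,ht)$. It is at most $|W|$-to-one, since $v\uB^-v^{-1}$ is one of the Borel subgroups containing $vg'v^{-1}t$. If $g'$ and $t$ are fixed by $F$, so is $v$.

By Proposition~\ref{dimension}(1), every fiber of $h$ on $g^G$ therefore has $O(q^{d-r})$ elements. Consequently it suffices to find $w\in W^F$ such that the number of pairs
\begin{equation}\label{pairs}
(g',t)\in g^G\times T\quad\text{with}\quad h(g')=w(t)t^{-1}
\end{equation}
is at least a constant times $q^d$. For ${}^2B_2$ and ${}^2F_4$, we take $w=-1$. As $|T|$ is odd, every $g'$ in the big cell gives such a pair.

In the remaining cases other than $\SU_{2m+1}(q)$, each $F$-orbit of simple roots consists of orthogonal roots, so $W^F$ contains a Coxeter element $w$ of $W$. Then $t\mapsto w(t)t^{-1}$ is an isogeny of $\uT$, and its image on $T$ has bounded index $e$, prime to $p$. The variety
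$$\{(k,\tau)\in\uG\times\uT\mid kgk^{-1}\in\uU^-\tau^e\uU\}$$
is \'etale over $\uG$. It has a rational point, since by \cite{EG} every non-central element of $G$ has a $G$-conjugate in $\uU^-\uU$. The component through this point is geometrically irreducible and defined over $\F_q$. The Lang--Weil estimate now gives enough pairs (\ref{pairs}).

Finally, let $G=\SU_{2m+1}(q)$, in the notation of \S3. Choose $E$ with $\rho_0(E,gE)\ge\min(2,m,\supp g)$. If $m=1$ and $g$ has a one-dimensional fixed space, require also that $E$ not be orthogonal to it. These are non-empty open conditions over $\bar\F_p$. (For the first, note that a matrix of size at least $4$ and support at least $2$ admits vectors with $v_1,v_2,gv_1,gv_2$ independent.) So they can be met for large $q$. By Lemma~\ref{complete} with $Y_0=0$, we may assume that $g\in U^-\SL(E)U$ and $gV_0\ne V_0$. After conjugating by $L\cong\GL(E)$, we may also assume that $g=u^-hu$ lies in the big cell.

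Let $\varepsilon$ denote the middle diagonal entry, so that $\varepsilon(h(g))=1$. The differential of $k\mapsto\varepsilon(h(kgk^{-1}))$ at $1$ is
$$Z\mapsto\varepsilon((u^-)^{-1}Zu^-)-\varepsilon(uZu^{-1}).$$
By triangularity, it vanishes only if both $u$ and $u^-$ commute with the projection onto $V_0$, which is not the case. So the hypersurface $\varepsilon(h(kgk^{-1}))=1$ has a smooth rational point. By Lang--Weil, at least a constant times $q^{d-1}$ elements $g'\in g^G$ satisfy $\varepsilon(h(g'))=1$.

Identify $T$ with $(\F_{q^2}^\times)^m$, and let $w(t_1,\ldots,t_m)=(t_m^{-q},t_1,\ldots,t_{m-1})$. The map $t\mapsto w(t)t^{-1}$ has kernel of order $q+1$ and image $T\cap\ker\varepsilon$. Each of these $g'$ therefore gives $q+1$ pairs (\ref{pairs}).
\end{proof}

\begin{thm}\label{bounded}
If $q$ is sufficiently large in terms of $r$, every $g\in G$ which is neither central nor exceptional is the commutator of a pair of generators of $G$.
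\end{thm}

\begin{proof}
By the theorem of Larsen and Pink \cite[Theorem~0.5]{LP}, a proper subgroup of $G$ is of one of two kinds. Either it lies in a proper closed subgroup of $\uG$ of bounded complexity, or its image in the adjoint group is fixed by a Steinberg endomorphism of which $F$ is a proper power.

Only $O(q^{r/2}\log q)$ elements of $T$ lie in subgroups of the second kind. A proper closed subgroup of $\uT$ of bounded complexity lies in the kernel of one of a bounded set of non-trivial characters, so only $O(q^{r-1})$ elements of $T$ lie in such subgroups. We can therefore choose $t$ as in Proposition~\ref{many}, lying in none of these groups and satisfying the hypothesis of Proposition~\ref{dimension}(3).

The centralizer of $t$ is connected, so every $g'\in\uX(t,t)\cap g^G$ has the form $[y,t]$ with $y\in G$. Suppose that $\langle y,t\rangle\neq G$. By the choice of $t$, $y$ lies in a proper closed subgroup $\uM\supset\uT$. If $\uM^\circ$ is reductive, then $g'\in\uM^\circ$. Otherwise, $\uM$ lies in a proper parabolic subgroup by the Borel--Tits theorem. By parts (2) and (3) of Proposition~\ref{dimension}, these cases account for only $O(q^{d-r-1})$ elements $g'$. Hence some conjugate of $g$ is the commutator of a generating pair, and so is $g$.
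\end{proof}

\section{Alternating groups}

\begin{prop}\label{alternating}
Let $n$ be large and $g\in A_n\setminus\{1\}$. Then $g$ is the commutator of a pair of generators of $A_n$, unless $n$ is even and $g$ is a $3$-cycle. In that case it is the commutator of a pair of generators of $S_n$.
\end{prop}

\begin{proof}
Choose a prime $P$ with $3n/4\le P\le n-3$. A transitive group containing a $P$-cycle is primitive, so it contains $A_n$ by Jordan's theorem. Let $j$ be $n$ minus the number of orbits of $g$. It is even, and $g$ has at least $n-2j$ fixed points.

Suppose that $j\ge4$, and put $k=\min(j/2,n-P)\ge2$. Choose a set $Y$ of $n-P-k$ fixed points of $g$. This is possible, since if $k<n-P$ then $j<n/2$, and so $n-P-k\le n/4-j/2\le n-2j$.

In each non-trivial cycle of $g$, choose a base point, a run of points immediately following it, and a disjoint run immediately preceding it. Runs may be empty. As $2k\le j$, we can arrange that the runs of the first kind consist of $k$ points $a_1,\ldots,a_k$, and those of the second kind of $k$ points $b_1,\ldots,b_k$. Deleting $Y$ and these $2k$ points from the cycles of $g$ leaves an even permutation $g_0$ of $P-k$ points. We have $g=\sigma'g_0\sigma^{-1}$, where each non-trivial cycle of $\sigma$ consists of a base point and the run following it, and each non-trivial cycle of $\sigma'$ consists of a base point and the run preceding it.

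Every even permutation is a product of two full cycles \cite{Bertram}, so $g_0=x_0'x_0^{-1}$ for $(P-k)$-cycles $x_0,x_0'$. Then $x=\sigma x_0$ and $x'=\sigma'x_0'$ are $P$-cycles, and $g=x'x^{-1}$. A permutation $y$ with $yxy^{-1}=x'$ may induce any bijection from $Y\cup\{b_1,\ldots,b_k\}$ to $Y\cup\{a_1,\ldots,a_k\}$. Let it send $b_i$ to $a_i$ for $i\ge2$, and let it lead from $b_1$ through all the points of $Y$ to $a_1$. Then $\langle x,y\rangle$ is transitive. Exchanging the roles of $a_1$ and $a_2$ if necessary, we can make $y$ even.

If $j=2$, let $x_0$ be the cycle $i\mapsto i+1$ on $\Z/(P-1)\Z$. Form $x$ by inserting a new point $a$ after $0$, and $x'$ by inserting a new point $b$ after $c$. Then $x'x^{-1}$ is a $3$-cycle for $c=0$ and a product of two disjoint transpositions for $c=1,2$. Let $y$ act by $i\mapsto i+c$ on $\Z/(P-1)\Z$, and on the other $n-P+1$ points by a single cycle taking $a$ to $b$. Then $yxy^{-1}=x'$, the group $\langle x,y\rangle$ is transitive, and $y$ has sign $(-1)^{c+n-P}$. This gives the remaining assertions.
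\end{proof}

\section{The exceptional fibers}

It remains to see that the elements we have excluded are true exceptions. Both obstructions follow from known results; for the second, compare \cite{Zm}.

\begin{prop}\label{obstruction}
If the commutator of two invertible matrices is a transvection, they generate a solvable group. If $n$ is large and even, a $3$-cycle is not the commutator of a pair of generators of $A_n$.
\end{prop}

\begin{proof}
If $[x,y]$ is a transvection, then $xy-yx$ has rank one. By the theorem of Laffey and Guralnick \cite{Laffey,Guralnick}, $x$ and $y$ are simultaneously triangularizable over an algebraic closure.

A pair generating $A_n$ or $S_n$ whose commutator is a $3$-cycle defines a square-tiled surface of genus two, with $n$ squares and a single cone point. Its period lattice is $\Z^2$, because the derived subgroup is transitive. For even $n$, McMullen \cite{McM} proved that all such surfaces form one $\SL_2(\Z)$-orbit. This action is induced by Nielsen moves, so it preserves the group generated up to conjugacy. By Proposition~\ref{alternating}, that group is $S_n$.
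\end{proof}

\begin{thm}\label{main}
Let $S$ be a non-abelian finite simple group of sufficiently large order, and let $g\in S$. There exist $x,y\in S$ with
$$[x,y]=g\qquad\text{and}\qquad\langle x,y\rangle=S$$
if and only if none of the following holds:
\begin{enumerate}
\item $g=1$;
\item $S=A_n$ with $n$ even, and $g$ is a $3$-cycle;
\item some isomorphism of $S$ with $\SL_n(q)$, $\SU_n(q)$, or $\Sp_n(q)$ takes $g$ to a transvection.
\end{enumerate}
\end{thm}

\begin{proof}
Necessity is clear for (1), and follows from Proposition~\ref{obstruction} for (2) and (3). For sufficiency, Proposition~\ref{alternating} allows us to assume that $S$ is of Lie type. In characteristic $2$, we regard groups of type $B_r$ as symplectic groups.

Write $S=G/Z(G)$, with $G$ as in Theorem~\ref{classical} if the rank is large, and as in Theorem~\ref{bounded} otherwise. The only non-central elements of $G$ which those theorems do not cover are transvections of linear, unitary, and symplectic groups, and their images under the graph automorphism of $\Sp_4(2^f)$. All of these are unipotent. If $Z(G)\ne1$, then $g$ has a lift which is not unipotent. If $Z(G)=1$, these elements are excluded by (3). In either case some lift of $g$ is the commutator of a generating pair of $G$, and we project this pair to $S$.
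\end{proof}

The Riemann existence theorem translates this as follows.

\begin{cor}
Let $S$ be as in Theorem~\ref{main} and let $g\in S$. A complex elliptic curve has a connected Galois cover with group $S$, unramified outside the origin and with local monodromy $g$ there, if and only if none of (1)--(3) holds.
\end{cor}

\end{document}
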